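\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cvlaw}{\stackrel{(d)}{\longrightarrow}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

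\title[The maximum of 2d directed polymers at criticality]{The limit law of the maximum of 2d directed polymers at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maximum, over a diffusive box, of the logarithm of the partition function of the two-dimensional directed polymer in a general environment. In the critical window we prove that this maximum converges in law after subtraction of
\[
2\sqrt{2\log N}+\big(2\log\tfrac43-\tfrac12\big)\log\log N .
\]
The limit is a non-degenerate function of the critical 2d stochastic heat flow, and it is not a randomly shifted Gumbel variable. The constant $\log\frac43$ comes from the interaction of three replicas. Previously the leading order was known, for Gaussian weights, by work of Cosco, Nakajima and Zeitouni. We also find the exact growth of the supremum of the mollified stochastic heat flow, and we determine the maximum up to $o(1)$ in the quasi-critical and sub-critical regimes.
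\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
The environment is a family $\omega(n,x)$, $n\ge1$, $x\in\Z^2$, of i.i.d.\ centered variables of unit variance such that $\Lambda(\beta):=\log\E[e^{\beta\omega(n,x)}]$ is finite for every $\beta\in\R$. We write $\rP_x$, $\rE_x$ for the law and expectation of the simple random walk $(S_n)$ on $\Z^2$ started at $x$, and $p_n(x):=\rP_0(S_n=x)$. The partition function at inverse temperature $\beta>0$ is
\[
W_N(x):=\rE_x\Big[e^{\sum_{n=1}^N(\beta\omega(n,S_n)-\Lambda(\beta))}\Big].
\]
Put $\Lambda_p:=\Lambda(p\beta)-p\Lambda(\beta)$, $\sigma^2:=e^{\Lambda_2}-1$ and $R_N:=\sum_{n=1}^Np_{2n}(0)$. Recall that $\pi R_N-\log N$ converges. We let $\beta=\beta_N$, and hence $\sigma=\sigma_N$, depend on $N$.

Caravenna, Sun and Zygouras \cite{CSZ17} showed that the model has a phase transition at $\sigma_N^2R_N=1$. Below it, $W_N(0)$ is asymptotically log-normal. In a window of width $1/\log N$ around it, $W_N(0)$ tends to zero, while the field $W_N(\cdot)$ converges to a random measure, the critical 2d stochastic heat flow \cite{CSZ23}. The quasi-critical regime of \cite{CCR} lies between the two.

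Cosco and Nakajima \cite{CN} estimated high moments of $W_N$ up to quasi-criticality, with the extreme values of $\log W_N(\cdot)$ as their motivation. Using these estimates, Cosco, Nakajima and Zeitouni found the leading order of the maximum for Gaussian weights, first in the sub-critical regime \cite{CNZ1} and then in the critical window \cite{CNZ2}, where
\[
\max_{|x|_\infty\le\sqrt N}\log W_N(x)=(2\sqrt2+o(1))\sqrt{\log N}\qquad\text{in probability.}
\]

In this paper we find the full centering of this maximum and prove that the centered maximum converges in law. The answer differs from the familiar one for log-correlated Gaussian fields in two ways. The centering contains a non-Gaussian contribution, which reverses the sign of the $\log\log N$ term. Moreover, small scales add no randomness in the limit: the limiting maximum can be read off from the stochastic heat flow.

\section{Results}

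We call the model \emph{sub-critical}, \emph{quasi-critical} or \emph{in the critical window} when, respectively,
\begin{gather}
\sigma_N^2R_N\to\hat\beta^2\in(0,1),\tag{SC}\label{SC}\\
\sigma_N^2R_N=1-\vartheta_N/\log N,\qquad 1\ll\vartheta_N\ll\log N,\tag{QC}\label{QC}\\
\sigma_N^2R_N=1-\vartheta_N/\log N,\qquad \vartheta_N\to\vartheta\in\R.\tag{CW}\label{CW}
\end{gather}
All centerings are expressed through the function
\begin{equation}\label{eq:m}
\m(k):=\sqrt{8k}+c_\star\log k,\qquad c_\star:=2\log\tfrac43-\tfrac12=0.0753\ldots
\end{equation}
A site is \emph{even} if the sum of its coordinates is even, and $\Z^2_{\rm ev}$ is the set of even sites. Throughout, $Q\subset\R^2$ is a closed square of positive area with sides parallel to the axes, and
\[
B:=\sqrt N\,Q\cap\Z^2_{\rm ev}.
\]

\subsection{The maximum in the critical window}
Under \eqref{CW}, by \cite{CSZ23} (see also \cite[Theorem A]{KPZ} for this form of the statement),
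\begin{equation}\label{eq:SHF}
\cZ_N:=\frac2N\sum_{x\in\Z^2_{\rm ev}}W_N(x)\,\delta_{x/\sqrt N}\ \cvlaw\ \cZ
\end{equation}
in the vague topology. Here $\cZ$ is the critical 2d stochastic heat flow at time one, with one free end, normalized so that its mean is Lebesgue measure. Its law depends only on $\vartheta$. Let $g_\varepsilon(x):=(\pi\varepsilon)^{-1}e^{-|x|^2/\varepsilon}$.

\begin{thm}\label{th:SHF}
For every $\vartheta\in\R$ and every square $Q$, the limit
\[
\cM(Q):=\lim_{\varepsilon\downarrow0}\ e^{-\m(\log(1/\varepsilon))}\max_{x\in Q}\,(g_\varepsilon*\cZ)(x)
\]
exists in $L^p$ for all $p<\infty$. The variable $\cM(Q)$ is almost surely positive and its law has unbounded support.
\end{thm}

\begin{thm}\label{th:main}
Assume \eqref{CW}. Then
\[
\max_{x\in B}\log W_N(x)-2\sqrt{2\log N}-c_\star\log\log N\ \cvlaw\ \log\cM(Q).
\]
The convergence holds jointly with \eqref{eq:SHF}, and jointly for finitely many squares.
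\end{thm}

\begin{rem}
(i) The limit is not of the form $cG+\Xi$ with $c>0$, $G$ a Gumbel variable and $\Xi$ independent of $G$. Indeed, such a variable has infinite exponential moments of order $p\ge1/c$.

(ii) Even and odd starting points see disjoint sets of weights. The centered maximum over all of $\sqrt NQ\cap\Z^2$, which is the quantity considered in \cite{CNZ2}, therefore converges to the larger of two independent copies of $\log\cM(Q)$. (Shifting the box by one site has no effect in the limit, by Lemma~\ref{lem:enlarge} and \eqref{eq:apriori}.)
\end{rem}

\subsection{The maximum below criticality}
Set
\[
K:=\pi/\sigma^2 .
\]
Under \eqref{CW}, $K-\log N$ converges. Under \eqref{SC} or \eqref{QC}, it tends to infinity and $K=O(\log N)$. Under \eqref{QC} it is equivalent to $\vartheta_N$.

\begin{thm}\label{th:QC}
Assume \eqref{SC} or \eqref{QC}. Then $e^{-\m(K)+\m(K-\log N)}\max_{B}W_N\to1$ in $L^2$. In particular, in probability,
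\[
\max_{x\in B}\log W_N(x)=\sqrt{8K}-\sqrt{8(K-\log N)}+c_\star\log\frac{K}{K-\log N}+o(1).
\]
\end{thm}

\subsection{Moment estimates}
We define the \emph{level} of a time $t\ge0$ by
\[
k(t):=K-\log(t\vee1).
\]
Thus $1/k(t)$ is the effective strength of the disorder at time scale $t$. Put $\jb z:=1+|z|$ and
\begin{equation}\label{eq:Gamma}
\Gamma_q(k,\ell):=\binom q2\log\Big(1+\frac\ell k\Big)+\log\Big(\frac43\Big)\frac{q^3\ell}{k^2}.
\end{equation}
The constant $c_\star$ originates in the following two-sided estimate.

\begin{thm}\label{th:mom}
There is a constant $C$, depending only on the law of $\omega$, with the following property. Let $t\in\mathbb N$ with $k:=k(t)\ge C$, let $2\le q\le4\sqrt k$ be an integer, let $0\le\ell\le k^{3/4}$, and suppose that $s:=te^{-\ell}\ge1$. Then, for all $x_1,\dots,x_q$ of the same parity,
\[
\Big|\log\E\Big[\prod_{i=1}^qW_t(x_i)\Big]-\Gamma_q(k,\ell)\Big|\le C+\frac Ck\sum_{i<j}\Big|\log\frac{\jb{x_i-x_j}^2}{s}\Big| .
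\]
\end{thm}

\subsection{Comparison with related works}
Theorem~\ref{th:main} replaces the error $o(\sqrt{\log N})$ of \cite{CNZ2} by a limit law, and Theorem~\ref{th:QC} replaces that of \cite{CNZ1} by $o(1)$. Both remove the assumption of Gaussian weights.

Moments of fixed order are studied in \cite{LyZ,LiZ}, and moments of growing order in \cite{CZ1,CZ2,CN}. For growing order, these papers identify the first term of \eqref{eq:Gamma} up to a factor $1+o(1)$. The upper bound of \cite{CN} requires $\binom q2\le\alpha k$ with $\alpha<1$. We need $q$ on both sides of $\sqrt{2k}$, and an additive error smaller than the second term of \eqref{eq:Gamma}. We therefore replace the expansion in diagrams by a comparison principle.

Several ideas come from elsewhere. The analogy with a branching random walk of decreasing variance is that of \cite{CNZ1}, and blocks of length $k^{2/3}$ are the natural ones for such processes \cite{FZ,MZ,Ma}. Products of two-body solutions are the classical trial functions of Jastrow \cite{Ja}, and the number $\log\frac43$ is familiar from second order perturbation theory for trapped planar bosons. Nested norms with increasing exponents appear in the theory of spin glasses \cite{Gu}. Keeping a population of controlled size is inspired by branching with selection \cite{BD}. Factorizations over time blocks separated by disorder-free gaps are used in \cite{CD,GT}, and the negligibility of thin time slabs is related to the black noise property of the flow \cite{GTb}.

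Apart from \eqref{eq:SHF}, we use two results on $\cZ$. Both hold for every $\vartheta$, and both serve only to show that the limit is non-degenerate. Gu and Tsai \cite{GT} proved that $\log(g_\varepsilon*\cZ)(0)$, centered at $-(\frac12+o(1))\log\log\frac1\varepsilon$ and divided by $(\log\log\frac1\varepsilon)^{1/2}$, is asymptotically standard normal. We only need the consequence
\begin{equation}\label{eq:GT}
\lim_{\varepsilon\downarrow0}\PP\big((g_\varepsilon*\cZ)(0)\le\varepsilon^c\big)=0\qquad\text{for all }c>0.
\end{equation}
Ganguly and Nam \cite[Theorem 1.1]{GN} proved that $\E[\cZ(\varphi)^h]\ge\exp(e^{ch})$ for large $h$, whenever $\varphi\ge0$ is smooth and $\varphi(0)>0$. We only need that $\cZ(\varphi)$ is unbounded.

\subsection{Notation}
For integers $n\ge0$ and $a\le b$, and $f:\Z^2\to\R$, let
\[
P_nf(x):=\rE_x[f(S_n)],\qquad
Z_{a,b}f(x):=\rE\Big[e^{\sum_{n=a+1}^b(\beta\omega(n,S_n)-\Lambda(\beta))}f(S_b)\,\Big|\,S_a=x\Big].
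\]
Then $Z_{a,c}=Z_{a,b}Z_{b,c}$ and $W_N=Z_{0,N}1$. Integrating out the environment on $(a,b]$ replaces $Z_{a,b}$ by $P_{b-a}$. By Jensen's inequality, this lowers expected maxima and $L^q$ norms. We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$ and $|\cdot|_q$ for the $\ell^q$ norm on a finite set.

The constants $c,C$ may change from line to line. In Sections~\ref{sec:mom} and~\ref{sec:block} they depend only on the law of $\omega$. From Section~\ref{sec:UB} on they may also depend on $Q$ and on a lower bound for $k(N)$. A level is \emph{large} if it exceeds such a constant. Since levels are at most $K$, we have $\beta\le Ck^{-1/2}$ for every large level $k$.

\subsection{Description of the proof}
We start with the heuristics. Raising the level by one multiplies the number of diffusive boxes by $e$. By Theorem~\ref{th:mom}, it adds about $\binom q2/k+\log(\frac43)q^3/k^2$ to the logarithm of the $q$-th moment. The maximum should therefore gain
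\[
\min_q\frac1q\Big(1+\binom q2\frac1k+\log\Big(\frac43\Big)\frac{q^3}{k^2}\Big)=\m'(k)+O(k^{-3/2}),
\]
with optimal exponent $q\approx\sqrt{2k}$. We group the levels in blocks of length $k^{2/3}$. Losing a power of $k$ in a $q$-th moment costs $O(k^{-1/2}\log k)$ in height, and a dyadic range of levels contains $O(k^{1/3})$ blocks. Such losses are summable. This is why only the first few levels remain random.

To prove Theorem~\ref{th:mom}, we multiply the exact solutions of all the two-replica problems. The product solves the $q$-replica problem up to a three-body potential, which we cancel with a corrector. This yields a subsolution and a supersolution.

For the upper bound on the maximum, we integrate out the blocks one at a time, using $\ell^q$ norms in space. The partition function of the later times is a very rough terminal condition. We smooth it by removing the disorder from a geometric sequence of thin slabs.

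The lower bound is needed only in expectation. We may then insert disorder-free gaps between the blocks, which leaves a branching process.

Finally, the upper bound controls a conditional second moment of the maximum, and the lower bound shows that the first moment nearly saturates it. So the maximum is close in $L^1$ to a function of the coarse scales.

\subsection{Structure of the paper}
Theorem~\ref{th:mom} is proved in Section~\ref{sec:mom}, and its upper bound is extended to rough terminal conditions in Section~\ref{sec:block}. Sections~\ref{sec:UB} and~\ref{sec:LB} contain the upper and lower bounds on the maximum. They are combined in Section~\ref{sec:proofs}. Section~\ref{sec:open} lists open questions. The appendices contain two general lemmas and the random walk estimates.

\section{Moments up to the three-body correction}\label{sec:mom}

In this section $t,k,q,\ell,s$ are as in Theorem~\ref{th:mom}. All configurations $x=(x_1,\dots,x_q)$ consist of sites of the same parity, $x_{ij}:=x_i-x_j$, and $e=(e_1,\dots,e_q)$ denotes independent steps of the walk. Let $H(x):=\sum_z\Lambda_{n(z)}$, where $n(z):=\#\{i:x_i=z\}$. Integrating over the environment gives
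\begin{equation}\label{eq:replica}
\E\Big[\prod_{i=1}^qZ_{0,t}f(x_i)\Big]=\rE_x^{\otimes q}\Big[e^{\sum_{n=1}^tH(S_n)}\prod_{i=1}^qf(S^i_t)\Big].
\end{equation}

\subsection{Pairs}
For even $z$, let $h_m(z):=\E[W_m(0)W_m(z)]\ge1$, $\tilde h_m(z):=(1+\sigma^2\one_{z=0})h_m(z)$ and $c_m:=\sigma^2h_m(0)$. Expanding $\prod_n(1+\sigma^2\one_{S^1_n=S^2_n})$, we get
\begin{equation}\label{eq:renewal}
\tilde h_m(z)=1+\sum_{n=0}^mc_{m-n}\,p_{2n}(z),\qquad h_{m+1}=P_2\tilde h_m .
\end{equation}
For $0\le m<t$ define the centered variables
\[
\eta_{ij}:=\frac{\tilde h_m(x_{ij}+e_i-e_j)}{h_{m+1}(x_{ij})}-1 .
\]

\begin{lem}\label{lem:pairs}
We have $c_m\le C/k$ for $m\le t$, and $c_m=\pi/k+O(k^{-2})$ for $t/4\le m\le t$. Moreover,
\begin{equation}\label{eq:pairs}
|\eta_{ij}|\le\frac C{k\jb{x_{ij}}},\qquad
\log h_t(z)=\log\Big(1+\frac1k\log_+\frac t{\jb z^2}\Big)+O\Big(\frac1k\Big).
\end{equation}
\end{lem}

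\begin{proof}
For $m\ge1$ we have $h_m(0)=\sum_{r\ge0}(\sigma^2R_m)^r\,\rP(\zeta_1+\dots+\zeta_r\le m)$, where the $\zeta_i$ are i.i.d.\ with law $p_{2n}(0)/R_m$ on $\{1,\dots,m\}$. Since $np_{2n}(0)\le1/\pi$, Markov's inequality shows that the probability is at least $1-r/(\pi R_m)$. With $\kappa:=K-\pi R_m=k(m)+O(1)$, we obtain
\[
\frac\pi\kappa\Big(1-\frac1\kappa\Big)\le c_m\le\frac\pi\kappa,
\]
which is also true for $m=0$. This gives the claims on $c_m$. The bound on $\eta_{ij}$ follows from \eqref{eq:renewal} and \eqref{eq:green}. So does the estimate on $h_t(z)=1+\sum_{n=1}^tc_{t-n}p_{2n}(z)$, in which the terms $n>t/2$ contribute $O(1/k)$.
\end{proof}

\subsection{Triples}
For a triple of sites, let $d$ and $D$ be the smallest and the largest of $\jb{x_{12}},\jb{x_{13}},\jb{x_{23}}$. The three-body potential is
\[
v_m(x_1,x_2,x_3):=\rE[\eta_{12}\eta_{13}+\eta_{12}\eta_{23}+\eta_{13}\eta_{23}].
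\]
Among any two of $\jb{x_{12}},\jb{x_{13}},\jb{x_{23}}$, one is at least $D/2$. Hence
\begin{equation}\label{eq:vbound}
|v_m|\le Ck^{-2}d^{-1}D^{-1}\le Ck^{-2}d^{-3/2}D^{-1/2}.
\end{equation}

\begin{lem}\label{lem:three}
For every triple $x$,
\[
\sum_{r=0}^{t-1}P_r^{\otimes3}v_{t-1-r}(x)=6\log\Big(\frac43\Big)\frac{\ell}{k^2}+O\Big(k^{-3/2}+k^{-2}\Big|\log\frac{D^2}s\Big|\Big).
\]
\end{lem}

\begin{proof}
Let $I$ be the set of integers $r$ with $k^{100}(s\vee D^2)<r<k^{-100}t$, and let $\mathcal E:=\log k+|\log(D^2/s)|$. By \eqref{eq:vbound} and Lemma~\ref{lem:heat}, the $r$-th term is at most $Ck^{-2}(r+1)^{-3/4}(D+\sqrt r)^{-1/2}$ in absolute value. So the terms $r\notin I$ contribute $O(k^{-2}\mathcal E)$. The sum $\sum_{r\in I}1/r$ equals $\ell+O(\mathcal E)$ and is at most $\ell\le k^{3/4}$. It is therefore enough to show that, for $r\in I$ and $m=t-1-r$,
\begin{equation}\label{eq:three}
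P_r^{\otimes3}v_m(x)=\frac{6\log(4/3)+O(k^{-1/4})}{k^2r}.
\end{equation}

Consider the term $\rE[\eta_{12}\eta_{13}]$ at a configuration with differences $x_{12}=z$ and $x_{13}=z'$, where $|z|,|z'|\in[\sqrt r/k,k\sqrt r]$. Then $k^{49}\le|z|\le k^{-49}\sqrt t$, and $1\le h_{m+1}(z)\le h_t(z)\le1+Ck^{-1/4}$. Let $\mathfrak a$ be the potential kernel of the walk. We split the sum in \eqref{eq:renewal} at $n=m/2$ and use Lemma~\ref{lem:pairs} and \eqref{eq:gauss}. For any two steps $e_1,e_1'$, this gives
\[
P_1\tilde h_m(z+e_1)-P_1\tilde h_m(z+e_1')=\frac\pi k\big(\mathfrak a(z+e_1')-\mathfrak a(z+e_1)\big)+O\Big(\frac1{k^2|z|}+\frac1{k\sqrt t}\Big).
\]
Averaging over $e_1'$ and using \eqref{eq:potential}, we find
\[
\rE[\eta_{12}\mid e_1]=-\frac2k\,\frac{e_1\cdot z}{|z|^2}+O\Big(\frac{k^{-5/4}}{|z|}\Big).
\]
Since $\eta_{12}$ and $\eta_{13}$ are independent given $e_1$,
\[
\rE[\eta_{12}\eta_{13}]=\frac2{k^2}\,\frac{z\cdot z'}{|z|^2|z'|^2}+O\Big(\frac{k^{-9/4}}{|z||z'|}\Big).
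\]

We now average over the positions of three walks after $r$ steps. By \eqref{eq:pairs} and \eqref{eq:gauss}, the configurations with $|z|$ or $|z'|$ outside $[\sqrt r/k,k\sqrt r]$ contribute $O(k^{-3}/r)$. On the others, $r\,z\cdot z'/(|z|^2|z'|^2)$ is a function of $(z,z')/\sqrt r$ bounded by $k^2$, with gradient at most $Ck^3$. As $r\ge k^{100}D^2$, the local limit theorem shows that the average of $\rE[\eta_{12}\eta_{13}]$ is $(2J+O(k^{-1/4}))/(k^2r)$, where
\[
J:=\rE\Big[\frac{G_1-G_2}{|G_1-G_2|^2}\cdot\frac{G_1-G_3}{|G_1-G_3|^2}\Big]
\]
and the $G_i$ are independent with density $g_1$. By Newton's theorem, each factor has conditional mean $(1-e^{-|G_1|^2})G_1/|G_1|^2$ given $G_1$. Since $|G_1|^2$ is a standard exponential variable, Frullani's formula gives
\[
J=\int_0^\infty(1-e^{-y})^2e^{-y}\,\frac{{\rm d}y}y=\log2-\log\frac32=\log\frac43 .
\]
The other two terms of $v_m$ are treated in the same way, and \eqref{eq:three} follows.
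\end{proof}

\subsection{A subsolution and a supersolution}
Write $H(x)=\Lambda_2\sum_{i<j}\one_{x_i=x_j}+H'(x)$. Since $q\beta\le C$, Taylor's formula gives $|\Lambda_p-\binom p2\Lambda_2|\le C\binom p3\beta^3$ for $p\le q$. Three walks can meet after one step only if $D\le3$. Hence, for some constant $C_0$,
\[
|H'(x+e)|\le C_0k^{-3/2}\sum_{|A|=3}(d^{-3/2}D^{-1})(x_A),
\]
where $A$ denotes a subset of $\{1,\dots,q\}$ and $x_A:=(x_i)_{i\in A}$. Define the following functions of a triple:
\begin{gather*}
\psi:=d^{-3/2}\big(k^{-9/4}D^{-1/2}+(C_0+1)k^{-3/2}D^{-1}\big),\\
w:=d^{-3/2}\phi(D),\qquad\text{where }\ \phi(D):=k^{-2}D^{-1/2}+k^{-3/2}D^{-1}.
\end{gather*}
With $\cW:=\sum_{|A|=3}w(x_A)$, we have
\begin{equation}\label{eq:slack}
\sum_{|A|=3}\psi(x_A)-|H'(x+e)|\ge k^{-1/4}\cW .
\end{equation}
For $0\le m\le t$, the correctors and the trial functions are
\[
u^\pm_m:=\sum_{r=0}^{m-1}P_r^{\otimes3}(v_{m-1-r}\pm\psi),\qquad
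\Phi^\pm_m(x):=\prod_{i<j}h_m(x_{ij})\prod_{|A|=3}e^{u_m^\pm(x_A)} .
\]

\begin{prop}\label{prop:super}
For $0\le m<t$ and all $\theta\in(\R^2)^q$,
\begin{align}
\rE\big[e^{H(x+e)}\Phi_m^-(x+e)\big]&\ge\Phi^-_{m+1}(x),\label{eq:sub}\\
\rE\big[e^{\sum_i\theta_i\cdot e_i+H(x+e)}\Phi_m^+(x+e)\big]&\le\Phi^+_{m+1}(x)\exp\Big(\sum_i|\theta_i|^2+\frac Ck\sum_{i<j}\frac{|\theta_i-\theta_j|}{\jb{x_{ij}}}\Big).\label{eq:super}
\end{align}
\end{prop}

\begin{proof}
Fix the sign. For $A=\{i,j\}$ let $\eta_A:=\eta_{ij}$. For $|A|=3$ let
\[
1+\eta_A:=\exp\big(u_m^\pm(x_A+e_A)-P_1^{\otimes3}u_m^\pm(x_A)\big).
\]
Since $u^\pm_{m+1}=P_1^{\otimes3}u_m^\pm+v_m\pm\psi$, we have the identity
\begin{equation}\label{eq:identity}
e^{H(x+e)}\Phi^\pm_m(x+e)=\Phi^\pm_{m+1}(x)\,e^{H'(x+e)-\sum_{|A|=3}(v_m\pm\psi)(x_A)}\prod_{|A|\in\{2,3\}}(1+\eta_A).
\end{equation}

\emph{Step 1: size of the factors.} We have $|v_m\pm\psi|\le Cw$. By \eqref{eq:pairs} and \eqref{eq:gradsum}, $|\eta_A|\le a_A$, where
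\[
a_{\{i,j\}}:=\frac C{k\jb{x_{ij}}},\qquad a_A:=Cd^{-1/2}\phi(D)\quad\text{for }|A|=3.
\]
In particular $\max_i\sum_{A\ni i}a_A\le C(q/k+q^2k^{-3/2})\le Ck^{-1/2}$. Write $A\sim A'$ if $A$ and $A'$ are distinct and intersect. We claim that
\begin{equation}\label{eq:closure}
\sum_{A\sim A'}a_Aa_{A'}\le C\cW,\qquad
\sum_{A\sim A',\,|A|=3}a_Aa_{A'}+q^2\sum_{|A|=3}a_A^2\le Ck^{-1/2}\cW .
\end{equation}
The terms with two pairs add up to at most $C\cW$, as in \eqref{eq:vbound}. For a triple we have $a_A^2\le Ck^{-3/2}w(x_A)$. This bounds the last sum, and also the terms with two triples, because a triple meets at most $3q^2$ others. Finally, let $A$ be a triple, $i\in A$ and $A'=\{i,l\}$. If $\jb{x_{il}}\ge d(x_A)$, then $a_Aa_{A'}\le Cw(x_A)/k$. Otherwise $l\notin A$, and we put $A'':=\{i,j,l\}$ for some $j\in A\setminus\{i\}$. Then $d(x_{A''})\le\jb{x_{il}}$ and $D(x_{A''})\le2D(x_A)$, so that $a_Aa_{A'}\le Cw(x_{A''})/k$. Each triple is used at most $Cq$ times in this way. This proves \eqref{eq:closure}.

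\emph{Step 2: expansion.} Let $\rE^\theta$ be the product law under which $e_i$ has weight proportional to $e^{\theta_i\cdot e_i}$. For $|A|\le3$, the laws of $e_A$ under $\rE^\theta$ and $\rE$ differ by at most $C\sum_{i\in A}|\theta_i|$ in total variation. Hence, for a triple $A$, we have $|\rE^\theta\eta_A|\le Ca_A^2+Ca_A\sum_{i\in A}|\theta_i|$. For the same reason, the three $\rE^\theta$-covariances between the pairs contained in $A$ add up to $v_m(x_A)+O(a_A\sum_{i\in A}|\theta_i|)$. Moreover,
\[
C\sum_i|\theta_i|\sum_{A\ni i,\,|A|=3}a_A\le\frac14\sum_i|\theta_i|^2+C'q^2\sum_{|A|=3}a_A^2 .
\]
Lemma~\ref{lem:product} and \eqref{eq:closure} now give
\begin{equation}\label{eq:expand}
\Big|\log\rE^\theta\prod_A(1+\eta_A)-\sum_{i<j}\log(1+\rE^\theta\eta_{ij})-\sum_{|A|=3}v_m(x_A)\Big|\le\frac14\sum_i|\theta_i|^2+Ck^{-1/2}\cW .
\end{equation}
For $\theta=0$, together with \eqref{eq:slack} and \eqref{eq:identity}, this proves \eqref{eq:sub}.

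\emph{Step 3: the tilt.} The variable $\eta_{ij}$ is invariant under $(e_i,e_j)\mapsto(-e_j,-e_i)$, so $\rE[\eta_{ij}(e_i+e_j)]=0$. Expanding the density of $(e_i,e_j)$ to first order, we get
\[
|\rE^\theta\eta_{ij}|\le Ca_{\{i,j\}}\big(|\theta_i-\theta_j|+|\theta_i|^2+|\theta_j|^2\big).
\]
(The bound is trivial if $|\theta_i|\vee|\theta_j|\ge1$.) The quadratic terms add up to at most $\frac14\sum_i|\theta_i|^2$. Since $\rE[e^{\theta_i\cdot e_i}]\le e^{|\theta_i|^2/2}$, \eqref{eq:super} follows from \eqref{eq:slack}, \eqref{eq:identity} and \eqref{eq:expand}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{th:mom}]
We have $\Phi_0^\pm=1$. By \eqref{eq:replica} and Proposition~\ref{prop:super} with $\theta=0$,
\begin{equation}\label{eq:sandwich}
\Phi_t^-(x)\le\E\Big[\prod_iW_t(x_i)\Big]\le\Phi_t^+(x).
\end{equation}
By Lemma~\ref{lem:heat},
\[
\sum_{r<t}P_r^{\otimes3}\psi\le Ck^{-9/4}\Big(1+\log_+\frac t{D^2}\Big)+Ck^{-3/2}\le Ck^{-3/2}+Ck^{-2}\Big|\log\frac{D^2}s\Big|.
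\]
So $u_t^\pm$ satisfies the estimate of Lemma~\ref{lem:three}. We sum it over the $\binom q3=q^3/6+O(q^2)$ triples, and we sum \eqref{eq:pairs} over the pairs. Since $q\le4\sqrt k$, this yields
\begin{equation}\label{eq:Phi}
\big|\log\Phi^\pm_t(x)-\Gamma_q(k,\ell)\big|\le C+\frac Ck\sum_{i<j}\Big|\log\frac{\jb{x_{ij}}^2}s\Big|,
\end{equation}
and the theorem follows.
\end{proof}

\begin{cor}\label{cor:avg}
For every integer $u\ge0$, and $q$ walks started at the same site,
\begin{equation}\label{eq:avg}
\big|\log\rE^{\otimes q}[\Phi_t^\pm(S_u)]-\Gamma_q(k,\ell)\big|\le C+C\Big|\log\frac s{u\vee1}\Big|.
\end{equation}
Moreover, if $\rho\ge1$, $y\in\R^2$ and $G(z):=e^{-|z-y|^2/(8\rho^2)}$, then
\begin{equation}\label{eq:confine}
\E\Big[\prod_iZ_{0,t}G(x_i)\Big]\le\Phi_t^+(x)\Big(\frac{\rho^2}{\rho^2+t}\Big)^{q/16}\exp\Big(-\frac{\sum_i|x_i-y|^2}{8(\rho^2+t)}\Big).
\end{equation}
\end{cor}

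\begin{proof}
Let $\xi_{ij}:=|\log(\jb{S_u^i-S_u^j}^2/(u\vee1))|$, so that $\rE[e^{\xi_{ij}/2}]\le C$. The pairs can be partitioned into $q$ matchings, and the $\xi_{ij}$ are independent within a matching. By H\"older's inequality,
\[
\rE\big[e^{(C/k)\sum_{i<j}\xi_{ij}}\big]\le\rE\big[e^{(Cq/k)\xi_{12}}\big]^{q/2}\le e^{C'q^2/k}.
\]
With \eqref{eq:Phi}, this gives the upper bound in \eqref{eq:avg}. The lower bound follows from Jensen's inequality.

Next let $b_m:=1/(8(\rho^2+m))$, which satisfies $b_m-4b_m^2\ge b_{m+1}$. We use $|z+e_i|^2=|z|^2+2z\cdot e_i+1$ and apply \eqref{eq:super} with $\theta_i=-2b_m(x_i-y)$. The last term in the exponent of \eqref{eq:super} is then at most $Cb_mq^2/k\le b_mq/2$. By induction on $m$,
\[
\E\Big[\prod_iZ_{0,m}G(x_i)\Big]\le\Phi_m^+(x)\exp\Big(-b_m\sum_i|x_i-y|^2-\frac q2\sum_{n<m}b_n\Big).
\]
Taking $m=t$ gives \eqref{eq:confine}.
\end{proof}

\section{One block with a rough terminal condition}\label{sec:block}

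In this section $t\ge1$ is real, $k=k(t)$ is large, $0\le\ell\le4k^{2/3}$ and $s=te^{-\ell}\ge1$. The numbers $u\in[0,s]$, $q\in[\sqrt k,2\sqrt k]$ and $T\in[t/4,t]$ are integers.

The quantity $\Gamma_q(k,\ell)$ changes by $O(1)$ when $k$ and $\ell$ do, and $\Gamma_{2q}(k,\ell)\le C\ell$. So \eqref{eq:sandwich} and \eqref{eq:avg}, applied with the horizon $T$, provide a constant $C_1$ such that
\begin{equation}\label{eq:M}
\|P_uZ_{0,T}1(x)\|_q^q\le\rE^{\otimes q}[\Phi^+_T(S_u)]\le M^q:=C_1\Big(\frac s{u\vee1}\Big)^{C_1}e^{\Gamma_q(k,\ell)}
\end{equation}
and $\|P_uZ_{0,T}1(x)\|_{2q}\le Me^{C\ell/q}$. Let $X$ be the contribution to $P_uZ_{0,T}1(x)$ of a set of paths of probability at most $e^{-y}$, where $y\ge k$. Interpolating between $L^1$ and $L^{2q}$, we get
\begin{equation}\label{eq:rare}
\|X\|_q\le Me^{(C\ell-y/2)/q}\le Me^{-y/k}.
\end{equation}

\subsection{Removing a thin slab}
\begin{lem}\label{lem:slab}
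If $1\le\tau\le tk^{-1000}$ and $|g|\le1$, then
\[
\big\|P_uZ_{0,T-\tau}(Z_{T-\tau,T}-P_\tau)g(x)\big\|_q\le C\sqrt q\,(\tau/t)^{1/70}M .
\]
\end{lem}

\begin{proof}
Tile the plane with squares $\Delta$ of side $\rho:=(t\tau)^{1/4}$, and let $\Delta^+$ be the union of $\Delta$ and its eight neighbours. The paths that move by more than $\rho$ at some point of their last $\tau$ steps have probability at most $Ce^{-c\sqrt{t/\tau}}$. By \eqref{eq:rare}, discarding them costs at most $2M\tau/t$.

Let $\xi_\Delta$ be the contribution to $P_uZ_{0,T}g(x)$ of the remaining paths that lie in $\Delta$ at time $T-\tau$. Condition on the environment up to time $T-\tau$. The quantity to be bounded is then the sum of the $\xi_\Delta$ minus their conditional means. The squares split into nine classes within which the $\xi_\Delta$ are conditionally independent. Also $|\xi_\Delta|\le X_\Delta:=P_uZ_{0,T}\one_{\Delta^+}(x)$. By symmetrization and Khintchine's inequality, the norm of the centered sum is at most
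\[
C\sqrt q\,\Big\|\Big(\sum_\Delta X_\Delta^2\Big)^{1/2}\Big\|_q\le C\sqrt q\,\Big\|\sum_\Delta X_\Delta\Big\|_q^{1/2}\Big\|\max_\Delta X_\Delta\Big\|_q^{1/2}.
\]
We have $\|\sum_\Delta X_\Delta\|_q\le9M$. We apply \eqref{eq:confine} with $y$ the center of $\Delta$, sum over $\Delta$ and use \eqref{eq:M}. This gives $\sum_\Delta\E[X_\Delta^q]\le C^q(\rho^2/t)^{q/16-1}M^q$. The lemma follows, since $\rho^2/t=(\tau/t)^{1/2}$ and $q$ is large.
\end{proof}

\subsection{A maximal function}
For $r>0$ let $F^{[r]}(x):=\sup_ye^{-|x-y|/r}|F(y)|$, so that $F^{[r]}(x)\le e^{|x-x'|/r}F^{[r]}(x')$. To the level $k=k(t)$ we attach
\begin{gather*}
r_k:=k^3\sqrt t,\qquad\tau_i:=2\lfloor2^{-i-1}tk^{-1000}\rfloor\quad(i\ge0),\\
\alpha_0:=1,\qquad\alpha_i:=k^{-1}2^{-i/100}\quad(i\ge1),
\end{gather*}
and we define
\begin{equation}\label{eq:N}
\cN_{k,r}f:=\sum_{i\ge0}\alpha_i\,(P_{\tau_i}f)^{[r]},\qquad\cN_k:=\cN_{k,r_k}.
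\end{equation}
The $\tau_i$ are even and eventually zero. Note that $\cN_{k,r}1\le1+C/k$.

\begin{prop}\label{prop:block}
Let $T\in[t/2,t]$, $r\ge r_k$ and $k\sqrt s\le r'\le r/2$. For every deterministic $f:\Z^2\to\R$ and every $x$,
\begin{align}
\E\big[|P_uZ_{0,T}f(x)|^q\big]&\le C\Big(\frac s{u\vee1}\Big)^Ce^{\Gamma_q(k,\ell)}\,\cN_{k,r}f(x)^q,\label{eq:b1}\\
\E\big[(P_uZ_{0,T}f)^{[r']}(x)^q\big]&\le C\,\frac{r'^2}s\Big(\frac s{u\vee1}\Big)^Ce^{\Gamma_q(k,\ell)}\,\cN_{k,r}f(x)^q,\label{eq:b2}\\
\E\big[\cN_{k+\ell,r'}(Z_{0,T}f)(x)^q\big]&\le k^C\,\frac{r'^2}s\,e^{\Gamma_q(k,\ell)}\,\cN_{k,r}f(x)^q.\label{eq:b3}
\end{align}
For $n\ge0$, the same bounds hold with $Z_{0,T}-Z_{0,T-\tau_n}P_{\tau_n}$ in place of $Z_{0,T}$, and with the sum defining $\cN_{k,r}f$ restricted to $i>n$.
\end{prop}

\begin{proof}
We start from the telescoping identity
\begin{equation}\label{eq:telescope}
Z_{0,T}f=Z_{0,T-\tau_0}P_{\tau_0}f+\sum_{i\ge1}Z_{0,T-\tau_{i-1}}\big(Z_{T-\tau_{i-1},T-\tau_i}-P_{\tau_{i-1}-\tau_i}\big)P_{\tau_i}f .
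\end{equation}
Write $P_{\tau_i}f=(P_{\tau_i}f)^{[r]}(x)\,g$, where $|g(y)|\le e^{|y-x|/r_k}$. For $j\ge0$, let $g^{(j)}$ be the restriction of $g$ to $\{y:j\le k|y-x|/r_k<j+1\}$. Then $|g^{(j)}|\le e^{(j+1)/k}$. A walk of at most $2t$ steps from $x$ ends in this set with probability at most $e^{-jk^2}$.

Apply $P_u$ to \eqref{eq:telescope}, evaluate at $x$, and leave out the factors $(P_{\tau_i}f)^{[r]}(x)$. By \eqref{eq:M} and \eqref{eq:rare}, the first term has $L^q$ norm at most
\[
M\sum_{j\ge0}e^{(j+1)/k-jk}\le(1+3/k)M .
\]
The slab in the $i$-th term has length $\tau\le2^{1-i}tk^{-1000}$. By Lemma~\ref{lem:slab} and \eqref{eq:rare}, that term has norm at most
\[
M\sum_{j\ge0}e^{(j+1)/k}\min\big\{C\sqrt q(\tau/t)^{1/70},\,2e^{-jk}\big\}\le C\sqrt q\,(\tau/t)^{1/100}M\le\alpha_iM .
\]
Hence $\|P_uZ_{0,T}f(x)\|_q\le(1+3/k)M\,\cN_{k,r}f(x)$, which gives \eqref{eq:b1}.

Let $F:=P_{\lceil u/2\rceil}Z_{0,T}f$. By Jensen's inequality, $|P_uZ_{0,T}f|^q\le P_{\lfloor u/2\rfloor}|F|^q$. Since $q/r'\le1/\sqrt s$, \eqref{eq:gauss} gives $p_{\lfloor u/2\rfloor}(z)e^{q|z|/r'}\le C/(u\vee1)$. Therefore
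\[
(P_uZ_{0,T}f)^{[r']}(x)^q\le\frac C{u\vee1}\sum_ye^{-q|x-y|/r'}|F(y)|^q .
\]
We take expectations, using \eqref{eq:b1} and $\cN_{k,r}f(y)\le e^{|x-y|/(2r')}\cN_{k,r}f(x)$. This yields \eqref{eq:b2}.

To get \eqref{eq:b3}, apply \eqref{eq:b2} with $u$ equal to each of the times $\tau_i$ attached to the level $k+\ell$. For these, $s/(u\vee1)\le k^C2^i$. Minkowski's inequality concludes, because $\sum_i\alpha_i2^{Ci/q}\le1+C/k$.

The last assertion is obtained by keeping only the terms $i>n$ in \eqref{eq:telescope}.
\end{proof}

\subsection{The optimal exponent}
\begin{lem}\label{lem:speed}
If $|q-\sqrt{2k}|\le k^{1/3}$, then
\[
\ell+\Gamma_q(k,\ell)-q\big(\m(k+\ell)-\m(k)\big)=\int_k^{k+\ell}\frac{(q-\sqrt{2z})^2}{2z}\,{\rm d}z+O(1).
\]
In particular, the left-hand side is $O(1)$ for $q=\lceil\sqrt{2k}\,\rceil$.
\end{lem}

\begin{proof}
We have $\m'(z)=\sqrt{2/z}-1/(2z)+2\log(\frac43)/z$. So the left-hand side equals the stated integral plus
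\[
q\log\Big(\frac43\Big)\int_k^{k+\ell}\Big(\frac{q^2}{k^2}-\frac2z\Big){\rm d}z=O\big(q\ell k^{-7/6}\big)=O(1).
\]
For the last claim, note that $\sqrt{2z}-\sqrt{2k}=O(k^{1/6})$ on $[k,k+\ell]$.
\end{proof}

\section{The upper bound}\label{sec:UB}

For even $u\ge0$ of positive level, set
\[
Y_u:=e^{-\m(k(u))}\max_{x\in B}P_uW_N(x).
\]
In particular, $Y_0=e^{-\m(K)}\max_BW_N$. Choose a large level $k_0\in[k(N),K]$ and let $k_{j+1}:=k_j+k_j^{2/3}$. For the indices with $k_j\le K$, define
\[
t_j:=e^{K-k_j},\qquad T_j:=\lfloor t_j\rfloor,\qquad q_j:=\big\lceil\sqrt{2k_j}\,\big\rceil,\qquad f_j:=Z_{T_j,N}\one_N,
\]
where $\one_N$ is the indicator of the sites with the parity of $N$. Let $\cF_j$ be generated by the environment after time $T_j$. Let $G_j$ be a maximal $(r_{k_j}/k_j)$-separated subset of $B$, and put
\[
F_j:=\big(e^{-\m(k_j)}\cN_{k_j}f_j(x)\big)_{x\in G_j},\qquad X_j:=|F_j|_{q_j}.
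\]
A dyadic range $[k,2k]$ contains $O(k^{1/3})$ of the $k_j$. Hence
\begin{equation}\label{eq:summable}
\sum_{i\ge j}k_i^{-1/2}\log^4k_i\le Ck_j^{-1/6}\log^4k_j .
\end{equation}

\begin{prop}\label{prop:UB}
If $k_{j+1}\le K$, then
\begin{equation}\label{eq:step}
\E\big[\,|F_{j+1}|_{q_j}^{q_j}\,\big|\,\cF_j\big]\le k_j^C\,X_j^{q_j}.
\end{equation}
For even $u$ with $k(u)\ge k_j$, and $1\le p\le q_j$,
\begin{equation}\label{eq:UB}
\E[Y_u^p\mid\cF_j]^{1/p}\le(1+k_j^{-1/7})X_j .
\end{equation}
\end{prop}

\begin{proof}
Let $\ell=k_{j+1}-k_j$. We apply \eqref{eq:b3} to $f_{j+1}=Z_{T_{j+1},T_j}f_j$, conditionally on $\cF_j$, with $r=r_{k_j}$ and $r'=r_{k_{j+1}}$. By Lemma~\ref{lem:speed},
\[
\E[F_{j+1}(x)^{q_j}\mid\cF_j]\le k_j^Ce^{-\ell}\big(e^{-\m(k_j)}\cN_{k_j}f_j(x)\big)^{q_j}.
\]
Replacing $x\in G_{j+1}$ by a nearest point of $G_j$ changes the right-hand side by a factor of at most $e^{q_j/k_j}$. Each point of $G_j$ is used at most $Ce^\ell$ times. This proves \eqref{eq:step}.

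Now let $m$ be such that $k_m\le k(u)<k_{m+1}$. Put $s=u\vee1$, $\ell=k(u)-k_m$ and $r'=k_m\sqrt s$, and let $G$ be a maximal $\sqrt s$-separated subset of $B$. Then
\[
\max_BP_uW_N\le e^{1/k_m}\max_G\,(P_uZ_{0,T_m}f_m)^{[r']}.
\]
We repeat the argument with \eqref{eq:b2} in place of \eqref{eq:b3}. Each point of $G_m$ is now used at most $Ck_m^4e^\ell$ times, and we get $\E[Y_u^{q_m}\mid\cF_m]\le k_m^CX_m^{q_m}$.

The exponents $q_i$ increase, so $X_{i+1}\le|F_{i+1}|_{q_i}$. By Jensen's inequality, $\E[X_{i+1}^p\mid\cF_i]\le k_i^{Cp/q_i}X_i^p$ for $j\le i<m$, and similarly for the last step. Iterating and using \eqref{eq:summable} gives \eqref{eq:UB}.
\end{proof}

\begin{cor}\label{cor:apriori}
Assume \eqref{CW} and fix a large $k_0\ge\sup_Nk(N)+2$. Then, for $N$ large,
\begin{equation}\label{eq:apriori}
\|X_0\|_{q_0}+\sup_{u:\,k(u)\ge k_0}\|Y_u\|_{q_0}\le C(k_0).
\end{equation}
\end{cor}

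\begin{proof}
Cut $(T_0,N]$ into $n\le C(k_0)$ intervals with lengths in $[t_0/2,t_0]$. Apply \eqref{eq:b3} to the $i$-th interval with $\ell=0$, $r'=2^{i-1}r_{k_0}$ and $r=2^ir_{k_0}$. This gives $\|\cN_{k_0}f_0(x)\|_{q_0}\le C(k_0)$. The cardinality of $G_0$ is at most $C(k_0)$, so $\|X_0\|_{q_0}\le C(k_0)$. The rest follows from \eqref{eq:UB}.
\end{proof}

\section{The lower bound}\label{sec:LB}

\begin{prop}\label{prop:LB}
Let $\tau\le N$ and $u\ge0$ be even, with $\kappa:=k(\tau)$ large and $k(u)\ge\kappa+2\kappa^{2/3}$. There is an integer $T'\le2\tau$ such that, for all deterministic $f\ge0$ and all $x_0\in B$,
\[
\E\Big[\max_{x\in B}P_uZ_{0,T'}f(x)\Big]\ge(1-\kappa^{-1/7})\,e^{\m(k(u))-\m(\kappa)}\,\hat P_\tau f(x_0),
\]
where $\hat P_\tau f(x):=\sum_{|z-x|\le\kappa\sqrt\tau}p_\tau(z-x)f(z)$.
\end{prop}

The proof follows a population of sites through the blocks. We use two kinds of steps. One gains a little more height than $\m$ and shrinks the population. The other gains a little less and enlarges it.

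\subsection{Good sites in one block}
Let $t\in\mathbb N$ with $k=k(t)$ large, and let $u\ge0$ be an integer such that $s:=u\vee1=te^{-\ell}$ with $\frac12k^{2/3}\le\ell\le3k^{2/3}$. Let $V(x)$ be the contribution to $P_uZ_{0,t}1(x)$ of the paths satisfying
\begin{equation}\label{eq:cone}
|S_n-x|\le k\sqrt{n\vee s}\qquad\text{for all }n\le u+t,
\end{equation}
where $n$ counts all steps, including the $u$ disorder-free ones. Put
\[
q:=\lceil\sqrt{2k}\,\rceil,\qquad L:=k^{1/3}\log^2k,\qquad U(x):=q\big(\log V(x)-\m(k+\ell)+\m(k)\big).
\]

\begin{lem}\label{lem:good}
For each $\varsigma\in\{-1,1\}$ there are a number $b$ with $k^{1/4}-1\le\varsigma b\le L+1$ and events $\cG(x)\subset\{U(x)\ge b\}$ with the following properties. The event $\cG(x)$ depends only on the environment at times in $(0,t]$ and within distance $2k\sqrt t$ of $x$. Moreover, for $|x-y|\le2\sqrt t$,
\[
\PP(\cG(x))\ge e^{-\ell-b-C\log^3k},\qquad
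\PP(\cG(x)\cap\cG(y))\le\frac{k^Ce^{2L}s}{s+|x-y|^2}\,\PP(\cG(x)).
\]
\end{lem}

\begin{proof}
\emph{Step 1: tilting.} Let $\delta:=\lceil k^{1/6}\log k\rceil$, so that $\delta L/q\asymp\log^3k$. For integers $p$ with $|p-q|\le2\delta$, let $\chi(p):=\ell+\log\E[e^{pU(x)/q}]$. Condition \eqref{eq:cone} fails with probability at most $C\ell e^{-ck^2}$. By \eqref{eq:sandwich}, \eqref{eq:avg} and \eqref{eq:rare}, we get $\log\E[V(x)^p]=\Gamma_p(k,\ell)+O(1)$. Lemma~\ref{lem:speed} then gives
\[
\chi(q)=O(1),\qquad\chi(q\pm\delta)\ge c\log^2k,\qquad\chi(p)=O(\log^2k).
\]
Fix $p:=q+\varsigma\delta$, and let $\nu$ be the law with density proportional to $V(x)^p$ with respect to $\PP$. By Markov's inequality,
\begin{gather*}
\nu\big(\varsigma U(x)>L\big)\le e^{\chi(p+\varsigma\delta)-\chi(p)-\delta L/q},\\
\nu\big(\varsigma U(x)<k^{1/4}\big)\le e^{\chi(q)-\chi(p)+\delta k^{1/4}/q}.
\end{gather*}
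Both bounds tend to zero as $k\to\infty$.

\emph{Step 2: a barrier.} Let $\mathcal T:=\{2^is:i\ge0\}\cap[1,t/2]$, a set with at most $k$ elements. For $n\in\mathcal T$, let $\mathcal E_n$ be generated by the environment after time $n$, and set
\[
\mathcal B_n(x):=\big\{\E[e^{U(x)}\mid\mathcal E_n]\le e^Ls/n\big\},\qquad
\Theta:=e^{\m(k)-\m(k(n))}\,\cN_{k(n)}(Z_{n,t}1)(x).
\]
We apply \eqref{eq:b1} on the time interval $(0,n]$, and \eqref{eq:b3} on $(n,t]$ with $f=1$ and $r$ large. With Lemma~\ref{lem:speed}, this gives, for $|p'-q|\le2\delta$,
\[
\E[e^{p'U(x)/q}\mid\mathcal E_n]\le\frac sn\,e^{C\log^2k}\,\Theta^{p'},\qquad\E[\Theta^{p'}]\le\frac nt\,e^{C\log^2k}.
\]
The first bound with $p'=q$ shows that $\Theta^q\ge e^{L/2}$ outside $\mathcal B_n(x)$. Therefore
\[
\nu\big(\mathcal B_n(x)^c\big)\le e^{\ell-\chi(p)}\,\frac sn\,e^{C\log^2k}\,\E[\Theta^{p+\delta}]\,e^{-\delta L/(2q)}\le e^{-c\log^3k}.
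\]

\emph{Step 3: the events.} By the pigeonhole principle, there is $b$ in the stated range such that
\[
\cG(x):=\{U(x)\in[b,b+1]\}\cap\bigcap_{n\in\mathcal T}\mathcal B_n(x)
\]
has $\nu$-probability at least $1/(4L)$. By translation invariance, $b$ can be taken independent of $x$. The event depends only on the weights visited by paths satisfying \eqref{eq:cone}. Undoing the tilt, we get
\[
\PP(\cG(x))\ge(4L)^{-1}e^{\chi(p)-\ell-(b+1)p/q}\ge e^{-\ell-b-C\log^3k}.
\]

The bound on pairs is trivial if $|x-y|^2<k^3s$. Otherwise choose $n\in\mathcal T$ with $n\le k^{-3}|x-y|^2<2n$. Up to time $n$, the paths allowed from $x$ and from $y$ visit disjoint sets of weights. So $\cG(x)$ and $U(y)$ are independent given $\mathcal E_n$. We have $\cG(y)\subset\mathcal B_n(y)\cap\{U(y)\ge b\}$, and on $\mathcal B_n(y)\in\mathcal E_n$ Markov's inequality gives $\PP(U(y)\ge b\mid\mathcal E_n)\le e^{2L+1}s/n$. The claim follows.
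\end{proof}

\subsection{Proof of Proposition~\ref{prop:LB}}
\emph{Step 1: blocks and gaps.} Choose even integers $\tau=s_0>s_1>\dots>s_m=u$ whose levels $\kappa_j:=k(s_j)$ satisfy, with $L_j:=\kappa_j^{1/3}\log^2\kappa_j$,
\[
\kappa_1=\kappa_0+7L_0+O(1),\qquad\kappa_j^{2/3}\le\kappa_{j+1}-\kappa_j\le3\kappa_j^{2/3}\quad(1\le j<m).
\]
For $j<m$ let $n_j:=2\lfloor s_j\kappa_j^{-12}/2\rfloor$, and let $T':=\sum_{j<m}(n_j+s_j)\le2\tau$. By Jensen's inequality, we may replace $P_uZ_{0,T'}$ by
\[
\tilde Z:=P_{s_m}Z^{(m-1)}P_{s_{m-1}}\cdots Z^{(1)}P_{s_1}Z^{(0)}P_{s_0},
\]
where $Z^{(0)}:=P_{n_0}$ and the $Z^{(j)}$, $j\ge1$, are independent copies of $Z_{0,n_j}$.

Let $V_j(x)$ be the variable $V(x)$ built from $P_{s_{j+1}}Z^{(j)}$, with $k=k(n_j)=\kappa_j+O(\log\kappa_j)$. For $j=0$ it is deterministic and at least $1-1/\kappa$. For $j\ge1$, Lemma~\ref{lem:good} applies, with a sign to be chosen below. We denote the corresponding $q$, $b$ and $\cG$ by $\bar q_j$, $b_j$ and $\cG_j$.

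For $0\le j<m$, the \emph{children} of a site $x\in B$ of generation $j$ are the points of $B\cap2\lceil\sqrt{s_{j+1}\vee1}\,\rceil\Z^2$ within distance $\sqrt{n_j}$ of $x$. There are at least $\kappa_j^{-C}e^{\kappa_{j+1}-\kappa_j}$ of them.

Let $x_0,\dots,x_m$ be a line of descent. A path counted in $V_j(x_{j+1})$ ends at an even site $y$ with $|y-x_j|\le\kappa_j^{-4}\sqrt{s_j}$. By \eqref{eq:ratio}, for such $y$,
\[
p_{s_j}(z-y)\ge(1-1/\kappa_j)\,p_{s_j}(z-x_j)\qquad\text{whenever }|z-x_j|\le\kappa_j\sqrt{s_j}.
\]
This range of $z$ contains all the sites that $V_{j-1}(x_j)$ allows after $s_j$ steps, or, for $j=0$, all those appearing in $\hat P_\tau f(x_0)$. Consequently
\begin{equation}\label{eq:factor}
\tilde Zf(x_m)\ge\hat P_\tau f(x_0)\prod_{j=0}^{m-1}(1-1/\kappa_j)V_j(x_{j+1}).
\end{equation}

\emph{Step 2: the choice of signs.} Define $\lambda_1:=6L_1$ and
\[
\lambda_{j+1}:=\lambda_j-b_j-\log^4\kappa_j,
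\]
where we take $\varsigma=-1$ in block $j$ if $\lambda_j\le7L_j$, and $\varsigma=1$ otherwise. We have $\kappa_j^{1/4}-1\le|b_j|\le L_j+2$ and $0\le L_{j+1}-L_j\le C\log^2\kappa_j$. By induction,
\[
5L_j\le\lambda_j\le9L_j\qquad(1\le j\le m).
\]
Also $0\le1/\bar q_{j-1}-1/\bar q_j\le C\kappa_j^{-5/6}$. We sum by parts and use \eqref{eq:summable}, which holds for $(\kappa_j)_{j\ge1}$ as well. This gives
\begin{equation}\label{eq:abel}
\sum_{j=1}^{m-1}\frac{b_j}{\bar q_j}\ge-\frac{\lambda_m}{\bar q_{m-1}}-\sum_{j=2}^{m-1}\lambda_j\Big(\frac1{\bar q_{j-1}}-\frac1{\bar q_j}\Big)-\sum_{j=1}^{m-1}\frac{\log^4\kappa_j}{\bar q_j}\ge-C\kappa^{-1/6}\log^4\kappa .
\end{equation}

\emph{Step 3: survival.} Let $\cP_1$ be the set of children of $x_0$, so that $|\cP_1|\ge e^{\lambda_1}$. For $j\ge1$, let $\cP_{j+1}$ consist of the children $y$ of points of $\cP_j$ for which $\cG_j(y)$ holds.

Condition on $\cP_j$, which is independent of $Z^{(j)}$, and suppose that $|\cP_j|\ge e^{\lambda_j}$. By Lemma~\ref{lem:good}, the mean of $|\cP_{j+1}|$ is at least $2e^{\lambda_{j+1}}\ge e^{5L_j}$. The points of $\cP_j$ are at least $2\sqrt{s_j}$ apart, so their families are disjoint and independent. Summing the bound on pairs within each family, we see that the variance of $|\cP_{j+1}|$ is at most $e^{3L_j}$ times its mean. By Chebyshev's inequality, $|\cP_{j+1}|\ge e^{\lambda_{j+1}}$ with probability at least $1-4e^{-2L_j}$.

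Thus $\cP_m\neq\emptyset$ with probability at least $1-1/\kappa$. Along the line of descent of a point of $\cP_m$ we have, for $j\ge1$,
\[
\log V_j(x_{j+1})\ge\m(\kappa_{j+1})-\m(\kappa_j)-C\kappa_j^{-1/2}\log\kappa_j+b_j/\bar q_j .
\]
Finally, $\m(\kappa_1)-\m(\kappa_0)\le C\kappa^{-1/6}\log^2\kappa$. The proposition follows from \eqref{eq:factor}, \eqref{eq:abel} and \eqref{eq:summable}.\qed

\subsection{Conclusion}
Let $\sE(u,T):=\E[\max_BP_uZ_{0,T}1]$. This quantity is at least one and is non-decreasing in $T$.

\begin{cor}\label{cor:LB}
For $\tau,\kappa,u$ as in Proposition~\ref{prop:LB}, and $0\le T\le N-2\tau$,
\[
\E[Y_u]\ge(1-2\kappa^{-1/7})\,e^{-\m(\kappa)}\,\sE(\tau,T).
\]
\end{cor}

\begin{proof}
We have $\sE(u,N)\ge\sE(u,T'+T)$. Apply Proposition~\ref{prop:LB} conditionally on $f:=Z_{T',T'+T}1$, with $x_0$ a maximizer of $\hat P_\tau f$ on $B$. It remains to replace $\hat P_\tau$ by $P_\tau$. Since $\E f=1$ and $N/\tau=e^{\kappa-k(N)}$, \eqref{eq:gauss} gives
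\[
\E\big[\max_B(P_\tau-\hat P_\tau)f\big]\le\sum_z\max_{x\in B}\,p_\tau(z-x)\one_{|z-x|>\kappa\sqrt\tau}\le C\frac N\tau e^{-c\kappa^2}\le e^{-\kappa}.\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We return to the notation of Section~\ref{sec:UB}.

\subsection{Proof of Theorem~\ref{th:QC}}
We show that if $k(N)$ is large and $\log N\ge3k(N)^{2/3}$, then
\begin{equation}\label{eq:QC}
\E\Big[\Big(e^{\m(k(N))-\m(K)}\max_BW_N-1\Big)^2\Big]\le Ck(N)^{-1/7}.
\end{equation}
Take $k_0=k(N)$. Then $f_0=\one_N$ and $G_0$ is a single point, so $X_0\le(1+C/k_0)e^{-\m(k_0)}$. By \eqref{eq:UB}, $\|e^{\m(k_0)}Y_0\|_2\le1+Ck_0^{-1/7}$. Corollary~\ref{cor:LB} with $\tau=2\lfloor N/4\rfloor$ and $T=u=0$ gives $\E[e^{\m(k_0)}Y_0]\ge1-Ck_0^{-1/7}$. Expanding the square proves \eqref{eq:QC}, and hence the theorem.\qed

\subsection{The maximum is determined by the coarse scales}
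From now on we assume \eqref{CW}, fix $k_0$ as in Corollary~\ref{cor:apriori}, and take $N$ large. Constants may depend on $k_0$ unless stated otherwise.

\begin{prop}\label{prop:cauchy}
If $\kappa\ge2k_0$ and $u,u'$ are even with $k(u),k(u')\ge\kappa$, then
\[
\E|Y_u-Y_{u'}|\le C\kappa^{-1/14}.
\]
\end{prop}

\begin{proof}
Let $J$ be the largest index with $2k_J\le\kappa$. By \eqref{eq:apriori}, and by Corollary~\ref{cor:LB} with $\tau=2\lfloor T_0/2\rfloor$ and $T=0$, we have $c\le\E Y_u\le C$.

\emph{Step 1: the supremum norm of $F_j$.} Let $j\le J$, and let $\tau_i$, $\alpha_i$ and $r=r_{k_j}$ be attached to the level $k_j$. The field $P_{\tau_i}f_j$ lives on one parity class. Up to a translation, it has the law of the restriction of $P_{\tau_i}Z_{0,N-T_j}1$ to the even sites. Moreover $r\le\sqrt N/k_j$. By Lemma~\ref{lem:enlarge},
\begin{equation}\label{eq:terms}
e^{-\m(k_j)}\,\E\big[\max_B(P_{\tau_i}f_j)^{[r]}\big]\le\Big(1+\frac C{k_j}\Big)e^{-\m(k_j)}\,\sE(\tau_i,N-T_j)\le C2^{i/200}.
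\end{equation}
For the last inequality we used $\sE(\tau_i,N-T_j)\le\sE(\tau_i,N)\le Ce^{\m(k(\tau_i))}$, which follows from \eqref{eq:apriori}, and
\[
\m(k(\tau_i))-\m(k_j)\le2k_j^{-1/2}(i+1001\log k_j).
\]
So the terms $i\ge1$ of \eqref{eq:N} contribute at most $C/k_j$ to $\E|F_j|_\infty$. For $i=0$ we bound the middle term of \eqref{eq:terms} by Corollary~\ref{cor:LB}, which applies because $2\tau_0\le T_j$ and $k(u)\ge2k_j$. We obtain
\begin{equation}\label{eq:supF}
\E|F_j|_\infty\le\exp(Ck_j^{-1/7})\,\E Y_u .
\end{equation}

\emph{Step 2: the mean of $X_J$.} Let $\gamma_j:=\E X_j/\E Y_u$. We have
\[
X_{j+1}\le|F_{j+1}|_{q_j}^{q_j/q_{j+1}}\,|F_{j+1}|_\infty^{1-q_j/q_{j+1}}.
\]
By H\"older's inequality, \eqref{eq:step} and \eqref{eq:supF}, for $j<J$,
\[
q_{j+1}\log\gamma_{j+1}\le q_j\log\gamma_j+C\log k_j+Ck_j^{-1/7}(q_{j+1}-q_j).
\]
Now $\gamma_0\le C$, $q_{j+1}-q_j\le Ck_j^{1/6}$ and $J\le Ck_J^{1/3}$. Summing over $j$, we get $q_J\log\gamma_J\le Ck_J^{1/2-1/7}$. Hence $\bar X:=(1+k_J^{-1/7})X_J$ satisfies
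\[
\E\bar X\le\E Y_u+Ck_J^{-1/7}.
\]

\emph{Step 3: saturation.} By \eqref{eq:UB}, $\E[Y_u^2\mid\cF_J]\le\bar X^2$. Therefore
\[
\E[(Y_u-\bar X)^2\mid\cF_J]\le2\bar X\big(\bar X-\E[Y_u\mid\cF_J]\big).
\]
By the Cauchy--Schwarz inequality,
\[
\E|Y_u-\bar X|\le(2\E\bar X)^{1/2}(\E\bar X-\E Y_u)^{1/2}\le Ck_J^{-1/14}.
\]
The same holds for $u'$, and $\bar X$ does not depend on $u$.
\end{proof}

\subsection{Proof of Theorems~\ref{th:SHF} and~\ref{th:main}}
\subsubsection{Convergence}
Let $k_\infty:=\lim_Nk(N)$ and $u_\varepsilon:=2\lfloor\varepsilon N/2\rfloor$. By the local limit theorem, \eqref{eq:gauss} and $\E W_N=1$,
\[
\E\Big|\max_BP_{u_\varepsilon}W_N-\max_Q\,g_\varepsilon*\cZ_N\Big|\longrightarrow0 .
\]
Cutting off $g_\varepsilon$ smoothly at a large radius changes $\max_Qg_\varepsilon*\cZ_N$ by a small amount in $L^1$, uniformly in $N$, and the same is true for $\cZ$. After the cutoff, the functional is vaguely continuous. So \eqref{eq:SHF} gives
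\[
Y_{u_\varepsilon}\ \cvlaw\ \cM_\varepsilon:=e^{-\m(k_\infty+\log(1/\varepsilon))}\max_Q\,g_\varepsilon*\cZ,
\]
jointly with \eqref{eq:SHF} and jointly for finitely many small $\varepsilon$ and finitely many $Q$.

By Proposition~\ref{prop:cauchy} and Fatou's lemma, $\cM_\varepsilon$ is Cauchy in $L^1$ as $\varepsilon\downarrow0$. Call its limit $\cM(Q)$. Since \eqref{eq:apriori} holds with $k_0$ arbitrarily large, $\limsup_{\varepsilon\downarrow0}\|\cM_\varepsilon\|_p<\infty$ for every $p$. So the convergence holds in every $L^p$.

Proposition~\ref{prop:cauchy} with $u'=0$ shows that $\lim_{\varepsilon\downarrow0}\limsup_N\E|Y_0-Y_{u_\varepsilon}|=0$. Hence $Y_0\cvlaw\cM(Q)$, jointly as claimed. Finally, $\m(k+O(1))-\m(k)\to0$ as $k\to\infty$, so our normalizations agree with those of the theorems. It remains to show that $\cM(Q)$ is unbounded and positive.

\subsubsection{The limit is unbounded}
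Apply Proposition~\ref{prop:LB} with $u=0$ and $\tau=2\lfloor T_0/2\rfloor$, conditionally on $f:=Z_{T',T'+\lfloor N/2\rfloor}1$. With Jensen's inequality, it gives $\E[Y_0\mid f]\ge c\hat P_\tau f(x_0)$ for a fixed $x_0\in B$. Hence, for all $b>0$,
\[
\E(Y_0-b)_+\ge\E\big(c\hat P_\tau W_{\lfloor N/2\rfloor}(0)-b\big)_+ .
\]
The horizon $\lfloor N/2\rfloor$ also satisfies \eqref{CW}, with another value of $\vartheta$. Let $\cZ'$ be the corresponding limit in \eqref{eq:SHF}. The ratio $\tau/N$ has a positive limit, and $Y_0$ is bounded in $L^2$. Letting $N\to\infty$, we get $\E(\cM(Q)-b)_+\ge\E(\cZ'(\varphi)-b)_+$ for some smooth compactly supported $\varphi\ge0$ with $\varphi(0)>0$. The right-hand side is positive for all $b$, by \cite{GN}.

\subsubsection{The limit is positive}
Let $\tau_i$, $\alpha_i$ and $r=r_{k_0}$ be attached to the level $k_0$, and fix $n\ge1$. Put $N':=T_0-\tau_n$ and $W':=Z_{0,N'}P_{\tau_n}f_0$. This is the partition function without the disorder on $(N',T_0]$.

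The proof of Proposition~\ref{prop:UB} does not use the sign of the $f_j$. We run it for $W_N-W'$, using the last assertion of Proposition~\ref{prop:block} in the block $j=0$. With \eqref{eq:terms}, we obtain
\begin{equation}\label{eq:remove}
e^{-\m(K)}\,\E\big[\max_B|W_N-W'|\big]\le C\sum_{x\in G_0}\sum_{i>n}\alpha_i\,\E\big[(P_{\tau_i}f_0)^{[r]}(x)\big]\le C2^{-n/200}.
\end{equation}

Let $x^*$ be a maximizer of $W_{N'}$ on $B$. The box $B$ contains a translate of $\sqrt{N'}Q\cap\Z^2_{\rm ev}$, and $k(N')\in[k_0,k_0+1]$. By \eqref{eq:QC} with horizon $N'$,
\[
\PP\big(W_{N'}(x^*)<\tfrac12e^{\m(K)-\m(k_0+1)}\big)\le C_2k_0^{-1/7},
\]
where $C_2$ does not depend on $k_0$.

We have $W'(x^*)=W_{N'}(x^*)\sum_y\mu(y)P_{\tau_n}f_0(y)$, where $\mu$ is the endpoint distribution at time $N'$ of the polymer started at $x^*$. It is independent of $f_0$. For $y$ of the parity of $N'$, the variable $P_{\tau_n}f_0(y)$ has the law of $P_{\tau_n}W_{N-T_0}(0)$. Let $\delta_n:=2^{-n/400}$. Markov's inequality, applied to $\mu\{y:P_{\tau_n}f_0(y)<\delta_n\}$, gives
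\[
\PP\Big(\sum_y\mu(y)P_{\tau_n}f_0(y)<\delta_n/2\Big)\le2\,\PP\big(P_{\tau_n}W_{N-T_0}(0)<\delta_n\big).
\]
The horizon $N-T_0$ satisfies \eqref{CW}, with a parameter that does not depend on $n$, and $\tau_n/(N-T_0)\to c2^{-n}$. By \eqref{eq:SHF} and \eqref{eq:GT}, the right-hand side vanishes when $N\to\infty$ and then $n\to\infty$.

The error in \eqref{eq:remove} is $C\delta_n^2$. Hence, for a suitable $c=c(k_0)>0$,
\[
\limsup_{n\to\infty}\ \limsup_{N\to\infty}\ \PP(Y_0<c\delta_n)\le C_2k_0^{-1/7}.
\]
It follows that $\PP(\cM(Q)=0)\le C_2k_0^{-1/7}$. Since $k_0$ is arbitrarily large, $\cM(Q)>0$ almost surely. We may therefore take logarithms in $Y_0\cvlaw\cM(Q)$, and both theorems are proved.\qed

\section{Discussion and open questions}\label{sec:open}
\begin{enumerate}
\item Is $\cM(Q)\ne\cM(Q')$ almost surely for disjoint squares $Q$ and $Q'$? By the joint convergence in Theorem~\ref{th:main}, this would imply that the rescaled position of the maximum converges to a point determined by $\cZ$.
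\item What is the geometry of the near-maximizers? The exponents $q_j$ diverge, so a bounded loss in height should buy an unbounded number of branches. We expect Cantor sets of dimension zero in place of a Poisson point process.
\item The rate in Proposition~\ref{prop:cauchy} is surely not optimal. By analogy with \cite{MZ}, we expect the next term in the centering to be of order $(\log N)^{-1/6}$. We also expect the convergence in Theorem~\ref{th:SHF} to hold almost surely.
\item An analogue of Theorem~\ref{th:main} for the minimum would require a version of Theorem~\ref{th:mom} for negative $q$, where the replica formula \eqref{eq:replica} is not available.
\end{enumerate}

\appendix

\section{Some technical lemmas}

\begin{lem}\label{lem:product}
Let $e_1,\dots,e_q$ be independent. For each set $A$ of two or three indices, let $\eta_A$ be a function of $(e_i)_{i\in A}$ with $|\eta_A|\le a_A$. If $\epsilon:=\max_i\sum_{A\ni i}a_A$ is smaller than a universal constant, then
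\[
\log\rE\prod_A(1+\eta_A)=\sum_A\log(1+\rE\eta_A)+\sum_{A\sim A'}\mathrm{Cov}(\eta_A,\eta_{A'})+O\Big(\epsilon\sum_{A\sim A'}a_Aa_{A'}\Big),
\]
where the last two sums run over unordered pairs of distinct intersecting sets.
\end{lem}

\begin{proof}
Dividing each factor by its mean, we may assume that $\rE\eta_A=0$. This multiplies the $a_A$ by at most three and the covariances by $1+O(\epsilon)$.

For a family $\mathcal S$ of sets, let $\rE_{\mathcal S}$ be the law tilted by $\prod_{A\in\mathcal S}(1+\eta_A)$. Let $\xi$ be a function of $(e_i)_{i\in I}$, where $|I|\le6$. Let $\mathcal S'$ consist of the sets of $\mathcal S$ that do not meet $I$, and let $\Pi:=\prod_{A\in\mathcal S\setminus\mathcal S'}(1+\eta_A)=1+O(\epsilon)$. Since $\rE_{\mathcal S'}\xi=\rE\xi$,
\begin{equation}\label{eq:cavity}
\rE_{\mathcal S}\xi=\frac{\rE_{\mathcal S'}[\xi\Pi]}{\rE_{\mathcal S'}[\Pi]}=\rE\xi+O(\epsilon\|\xi\|_\infty).
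\end{equation}
Now take $I=A\notin\mathcal S$ and $\xi=\eta_A$. Put $\alpha:=\sum_{A'\in\mathcal S\setminus\mathcal S'}a_{A'}\le3\epsilon$, so that $\Pi=1+\sum_{A'\in\mathcal S\setminus\mathcal S'}\eta_{A'}+O(\alpha^2)$. We insert this in the first equality of \eqref{eq:cavity}, and we estimate $\rE_{\mathcal S'}[\eta_A\eta_{A'}]$ by \eqref{eq:cavity} itself. This gives
\[
\log(1+\rE_{\mathcal S}\eta_A)=\sum_{A'\in\mathcal S,\,A'\sim A}\rE[\eta_A\eta_{A'}]+O(\epsilon\,a_A\alpha).
\]
The left-hand side is the increase of $\log\rE\prod(1+\eta)$ when $A$ is added to $\mathcal S$. Adding the sets one at a time proves the lemma.
\end{proof}

\begin{lem}\label{lem:enlarge}
Let $\xi\ge0$ be an integrable random field on $\Z^2$ whose law is invariant under translations by $2\Z^2$. Let $Q_1,Q_2$ be axis-parallel squares of sides $\rho_2\ge\rho_1\ge10$. Then
\[
\E\big[\max_{Q_2}\xi\big]\le\Big(\frac{\rho_2+4}{\rho_1-4}\Big)^2\,\E\big[\max_{Q_1}\xi\big].
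\]
If $\rho_2=\rho_1$ and $1\le r\le\rho_1$, then $\E[\max_{Q_2}\xi^{[r]}]\le(1+Cr/\rho_1)\,\E[\max_{Q_1}\xi]$.
\end{lem}

\begin{proof}
Call the sets $2z+\{0,1\}^2$ cells. Let $\mathsf f(n,n')$ be the expected maximum of $\xi$ over a rectangle of $n\times n'$ cells, with $\mathsf f(0,n')=0$. Adding a column on the right raises the maximum at least as much if the leftmost column has been removed. So $\mathsf f$ is concave in $n$, and $\mathsf f(n,n')/n$ is non-increasing in $n$. The same holds in $n'$. The square $Q_1$ contains $n\times n$ cells with $n=\lfloor\rho_1/2\rfloor-1$, and the sites of $Q_2$ are covered by $n\times n$ cells with $n=\lfloor\rho_2/2\rfloor+2$. This gives the first claim. The second follows from the first and from
\[
\max_{Q_2}\xi^{[r]}\le\int_0^\infty e^{-v}\max\{\xi(y):\operatorname{dist}(y,Q_2)\le rv\}\,{\rm d}v .\qedhere
\]
\end{proof}

\section{Random walk estimates}

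We use the following standard facts; see \cite[Chapters 2 and 4]{LL}. The first two also follow from Stirling's formula, since $p_n$ is a product of two binomial probabilities. Let $v$ be even with $|v|\le2$. For all $n\ge0$ and $z\in\Z^2$,
\begin{equation}\label{eq:gauss}
p_n(z)+\sqrt{n+1}\,|p_n(z+v)-p_n(z)|\le\frac C{n+1}\,e^{-c|z|^2/(n+1)} .
\end{equation}
For $n$ large, $z$ of the parity of $n$ and $|z|\le n/4$,
\begin{equation}\label{eq:ratio}
p_n(z+v)/p_n(z)=1+O(\jb z/n).
\end{equation}
By \eqref{eq:gauss} and the local limit theorem, for even $z$,
\begin{equation}\label{eq:green}
\sum_{n\ge0}|p_{2n}(z+v)-p_{2n}(z)|\le\frac C{\jb z},\qquad\sum_{n=1}^tp_{2n}(z)=\frac1\pi\log_+\frac t{\jb z^2}+O(1).
\end{equation}
The potential kernel $\mathfrak a(z):=\sum_{n\ge0}(p_n(0)-p_n(z))$ satisfies
\begin{equation}\label{eq:potential}
\mathfrak a(z)=\frac2\pi\log|z|+\mathrm{const}+O(|z|^{-2}).
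\end{equation}

\begin{lem}\label{lem:heat}
Let $b\in\{\frac12,1\}$, and let $V$ be a function of three sites of the same parity with $|V|\le d^{-3/2}D^{-b}$. Then, for $r\ge0$ and any two triples of steps $e,e'$,
\begin{multline*}
|P_r^{\otimes3}V(x)|+\sqrt{r+1}\,\big|P_r^{\otimes3}V(x+e)-P_r^{\otimes3}V(x+e')\big|\\
\le C(d+\sqrt r)^{-3/2}(D+\sqrt r)^{-b}.
\end{multline*}
Consequently, for any sequence $(V_r)$ of such functions,
\begin{equation}\label{eq:gradsum}
\sum_{r\ge0}\big|P_r^{\otimes3}V_r(x+e)-P_r^{\otimes3}V_r(x+e')\big|\le Cd^{-1/2}D^{-b}.
\end{equation}
\end{lem}

\begin{proof}
We have $|V(x)|\le\sum\jb{x_{ij}}^{-3/2}\jb{x_{il}}^{-b}$, where the sum is over the orderings $(i,j,l)$ of the three indices. By \eqref{eq:gauss}, it suffices to bound the convolution of each summand with three independent Gaussian kernels of variance of order $r+1$.

For $0<\alpha<2$, the convolution of $\jb z^{-\alpha}$ with one such kernel is at most $C(\jb z+\sqrt r)^{-\alpha}$. We use this for the variables $x_j$ and $x_l$. Moving $x_i$ by $y$ changes the resulting bound by a factor of at most $C(1+|y|/\sqrt{r+1})^3$, which is integrable against the third kernel. So the convolution is at most $C(\jb{x_{ij}}+\sqrt r)^{-3/2}(\jb{x_{il}}+\sqrt r)^{-b}$. One of $\jb{x_{ij}}$, $\jb{x_{il}}$ is at least $D/2$, and $b\le3/2$. This gives the first claim. The second follows from $\sum_r(r+1)^{-1/2}(d+\sqrt r)^{-3/2}\le Cd^{-1/2}$.
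\end{proof}

\end{document}
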